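\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\MM}{\mathbb M}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\argmax}{argmax}

\title{Limit distributions of the least squares and simple score estimators in semi-parametric target localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sensor network can locate a target when all that is known about the signal is that it weakens with distance. Patra, Banerjee and Michailidis proposed two estimators for this problem that need no tuning. They proved that the simple score estimator (SSCE) is asymptotically normal when the errors have six moments and the attenuation is strictly monotone, and they left the rate of the least squares estimator (LSE) open. We find the limit law of both estimators. For the SSCE a finite variance suffices and the attenuation may have flat pieces, which add an explicit non-Gaussian term to the limit. For the LSE, under regularity conditions and with errors independent of the design, the exact rate is $n^{4/9}$. Its limit is the maximizer of a Gaussian process with quadratic drift. In particular the LSE is not $\sqrt n$ consistent, even with Gaussian errors. The same holds in the monotone single index model with two or three covariates.
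\end{abstract}

\section{Introduction}

Sensors at i.i.d.\ locations $X_1,\dots,X_n\in\R^d$ record a signal sent from an unknown position $\theta_0$. Patra, Banerjee and Michailidis \cite{PBM}, henceforth PBM, modelled the readings as
\begin{equation}\label{model}
Y=\eta_0(|\theta_0-X|^2)+\eps,\qquad \E(\eps\mid X)=0,
\end{equation}
where $\eta_0$ is unknown and nonincreasing. For each candidate location one can fit $\eta_0$ by isotonic regression. Minimizing the residual sum of squares over locations gives the LSE. Making the residuals orthogonal to the sensor positions gives the SSCE.

The main result of PBM, their Theorem 3.4, is that the SSCE is $\sqrt n$ consistent and asymptotically normal. It requires six error moments, a strictly decreasing $\eta_0$, and smoothness and nondegeneracy conditions on the design. It builds on work for current status regression \cite{GH} and for the monotone single index model \cite{BGH,BG}, where the responses are bounded or have exponential moments.

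Much less is known about the LSE. With $q\ge5$ error moments PBM bound its error by $O_p(n^{-1/3+1/q})$. They conjecture that it converges faster than $n^{1/3}$ but is not $\sqrt n$ consistent. The corresponding question for the monotone single index model is an old one. There, to our knowledge, the best proved rate is $n^{1/3}$ \cite{BDJ}, while Tanaka \cite{Tan} conjectured $n^{9/20}$ from simulations; see the account in \cite{BG}. For a convex link, a variant of the LSE is efficient \cite{KPS}.

Our results are as follows.
\begin{enumerate}
\item We prove the limit theorem for the SSCE assuming only $\E\eps^2<\infty$, with arbitrary dependence of the error law on $X$. The theorem covers every root of the score in the monitoring region and does not need strict monotonicity. It also corrects a factor of $4$ in the covariance stated by PBM.
\item We prove that $n^{4/9}$ times the error of the LSE has a nondegenerate limit, which we identify. This establishes the conjecture of PBM for errors that are independent of $X$ and have more than $18$ moments.
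\item We obtain the same rate and type of limit in the monotone single index model with two or three covariates.
\end{enumerate}

The exponent has a simple explanation. The isotonic fit has about $n^{1/3}$ jumps, each of size about $n^{-1/3}$. Moving $\theta$ by $\delta$ carries about $n\delta$ sensors across each jump. This changes the sum of squares by nearly independent amounts of order $n^{-1/3}(n\delta)^{1/2}$, whose total is of order $n^{1/3}\delta^{1/2}$. The total balances the drift $n\delta^2$ at $\delta=n^{-4/9}$.

Several tools are borrowed. Describing an isotonic fit through its level sets, and deriving central limit theorems for its global functionals by blocking, go back to \cite{Gro,GHL}. The Bessel limit of Brownian motion near its maximum is from \cite{AGP}, and the final argmax step is that of \cite{KP}. For the SSCE we centre $X$ at its conditional mean as in \cite{GH,BGH,PBM}, and we use the derivative of the least concave majorant from \cite{BM,BF}.

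\paragraph{Organization.} Section~\ref{sec:model} sets up the model and the estimators. Section~\ref{sec:asy} states the limit theorems. Section~\ref{sec:sim} compares them with published simulations, and Section~\ref{sec:end} lists what remains open. All proofs are in the Appendix.

\section{Model identifiability and estimation}\label{sec:model}

We work with distances rather than squared distances. Put
\[
R_\theta(x)=|x-\theta|,\quad R=R_{\theta_0},\quad V=(X-\theta_0)/R,\quad g(r)=\eta_0(r^2),\quad \mu=g(R).
\]
Let $[r_-,r_+]$ be the range of $R$ on the support of $X$, and put $a_-=g(r_+)$ and $a_+=g(r_-)$. Let $\lambda$ be the density of $R$ and $\nu_r$ the law of $V$ given $R=r$.

\begin{itemize}
\item[\bf(A1)] The support $\X$ of $X$ is compact and convex with nonempty interior, and $X$ has a bounded density $f$. The parameter set $\Theta$ is bounded and has $\theta_0$ as an interior point.
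\item[\bf(A2)] The function $g$ is nonincreasing and continuously differentiable, and $a_-<a_+$. If $d=1$, we also require $\P(g'(R)\ne0,\ \Var(V\mid R)>0)>0$.
\end{itemize}
For $d\ge2$ the law $\nu_r$ has a density on the sphere. Hence, in every dimension, the matrices
\[
J=\E\big[|g'(R)|\,R\Cov(V\mid R)\big],\qquad \mathcal I=\E\big[g'(R)^2\Cov(V\mid R)\big]
\]
are positive definite. We use identifiability in the following uniform form.

\begin{lemma}\label{ident}
Under (A1) and (A2), for each $\kappa>0$ the quantity $\E(\mu-\phi(R_\theta))^2$ is bounded away from zero over all nonincreasing $\phi$ and all $\theta\in\Theta$ with $|\theta-\theta_0|\ge\kappa$.
\end{lemma}

Let $\tilde m_\theta$ minimize $\sum_i(Y_i-m(X_i))^2$ over functions $m=\phi(R_\theta)$ with $\phi$ nonincreasing. Its values are the slopes of the least concave majorant (LCM) of the cumulative sums of the $Y_i$, ordered by distance from $\theta$. As in the cumulative sum construction used by PBM, no sign constraint is imposed.

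\paragraph{Least squares estimator.} The LSE $\check\theta$ is any minimizer over $\Theta$ of $L_n(\theta)=\sum_i(Y_i-\tilde m_\theta(X_i))^2$.

\paragraph{Simple score estimator.} The SSCE $\hat\theta$ is any zero crossing in $\Theta$ of
\[
\MM_n(\theta)=n^{-1}\sum_i\big(Y_i-\tilde m_\theta(X_i)\big)X_i .
\]
Following \cite{GH}, this means that each coordinate of $\MM_n$ takes both a nonnegative and a nonpositive value in every neighbourhood of $\hat\theta$.

\section{Asymptotic analysis of the estimators}\label{sec:asy}

\subsection{Asymptotic analysis of the LSE}

\begin{itemize}
\item[\bf(B1)] $d\le3$, the restriction of $f$ to $\X$ is Lipschitz and positive, and $g'<0$ on $(r_-,r_+)$.
\item[\bf(B2)] The error $\eps$ is independent of $X$, has variance $\sigma^2>0$, and $\E|\eps|^q<\infty$ for some $q>18$.
\end{itemize}

We first construct the limit. Let $B$ be a two-sided standard Brownian motion, and put
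\[
\tau(x)=\argmax_u\{B(u)-(u-x)^2\},\qquad \pi(x)=\P(\tau(x)=\tau(0)),\qquad \gamma=\int_\R\pi(x)\,dx .
\]
Let $\beta$ be a two-sided Bessel(3) process, that is, two independent Bessel(3) processes started at $0$ and run in opposite directions. Independently, let $W_r(s,h)$, for $s\in\R$ and $h\in\R^d$, be a continuous centred Gaussian process with covariance
\[
\E W_r(s,h)W_r(s',h')=\int_\R\Cov\big(\one\{z\le s+h^\top V\},\one\{z\le s'+h'^\top V\}\,\big|\,R=r\big)\,dz .
\]
Define
\begin{align}
\zeta_r(h)&=\sup_{s\in\R}\Big\{W_r(s,h)-\int\beta(s+h^\top v)\,\nu_r(dv)\Big\},\label{zeta}\\
K(h,h')&=4^{1/3}\gamma\,\sigma^{8/3}\int_{r_-}^{r_+}|g'(r)|^{4/3}\lambda(r)^{2/3}\Cov\big(\zeta_r(h),\zeta_r(h')\big)\,dr .\label{K}
\end{align}

\begin{theorem}\label{thm:lse}
Suppose (A1), (A2), (B1) and (B2) hold. Then $K$ is the covariance of a continuous centred Gaussian process $G$ on $\R^d$. This process has stationary increments, and $K(ch,ch)=|c|K(h,h)>0$ for $c\neq0$ and $h\ne0$. Moreover,
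\begin{equation}\label{lselimit}
n^{4/9}(\check\theta-\theta_0)\xrightarrow{D}\argmax_{h\in\R^d}\Big\{G(h)-\tfrac12h^\top\mathcal Ih\Big\}.
\end{equation}
The maximizer is almost surely unique and nonzero. In particular, $\sqrt n\,|\check\theta-\theta_0|\to\infty$ in probability.
\end{theorem}

For $d=1$ the process $G$ is a multiple of Brownian motion, and the limit is $(4K(1,1)/\mathcal I^2)^{1/3}\tau(0)$, a multiple of Chernoff's variable. For Gaussian errors $\check\theta$ is the maximum likelihood estimator, so that estimator does not attain the parametric rate.

The proof uses little about spheres, and it also gives the following result.

\begin{theorem}\label{thm:sim}
Let $Y=g(\alpha_0^\top X)+\eps$ with $|\alpha_0|=1$ and $d\in\{2,3\}$. Put $R=\alpha_0^\top X$ and $V=R\alpha_0-X$. Suppose that $\X$, $f$, $g$ and $\eps$ satisfy (A1), (A2), (B1) and (B2) with this $R$. Let $\check\alpha$ minimize the sum of squares over unit vectors and nonincreasing links. Then $n^{4/9}(\check\alpha-\alpha_0)$ converges to the limit in \eqref{lselimit}, with $h$ ranging over $\alpha_0^\perp$.
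\end{theorem}

\subsection{Asymptotic analysis of the SSCE}

Here $d$ is arbitrary, and (B1) and (B2) are not assumed.
\begin{itemize}
\item[\bf(A3)] $\E\eps^2<\infty$.
\item[\bf(A4)] For $\theta$ near $\theta_0$, the functions $H_\theta(r)=\E(X\mid R_\theta=r)$ have versions of uniformly bounded total variation.
\end{itemize}
Condition (A4) is one of the bounds that PBM extract from their smoothness assumption (A6), in their Lemma F.2. It holds whenever $f$ is semialgebraic, for example for the uniform law on a polytope or an ellipsoid. In that case the family $H_\theta$ is definable in an o-minimal structure \cite{CLR}, so each coordinate has a bounded number of monotone pieces.

Let $Q$ be the quantile function of $R$, and put $\bar H=H_{\theta_0}\circ Q$. Let $(Z,W)$ be jointly centred Gaussian, with $W$ continuous, and with the same covariances as
\[
\eps\,(X-H_{\theta_0}(R))\qquad\text{and}\qquad\big(\eps\,\one\{R\le Q(p)\}\big)_{0\le p\le1}.
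\]
For $w\in C[0,1]$, define $\mathcal Lw$ as follows. On each maximal interval where $g\circ Q$ is constant, $\mathcal Lw$ is the LCM of the restriction of $w$. Elsewhere $\mathcal Lw=w$.

\begin{theorem}\label{thm:ssce}
Suppose (A1)--(A4) hold. With probability tending to one, $\MM_n$ has a zero crossing in $\Theta$. Every choice $\hat\theta$ of zero crossing satisfies
\[
\sqrt n(\hat\theta-\theta_0)\xrightarrow{D}J^{-1}(Z+\Xi),\qquad \Xi=\int_0^1(\mathcal LW-W)\,d\bar H .
\]
If $g$ is strictly decreasing on $[r_-,r_+]$, then $\Xi=0$ and the limit is $N(0,J^{-1}\Sigma J^{-1})$, where
\[
\Sigma=\E\big[\eps^2(X-\E(X\mid R))(X-\E(X\mid R))^\top\big].
\]
\end{theorem}

\begin{remark}
Suppose $\eps$ is nondegenerate and independent of $X$. Then $\Sigma$ is finite only under (A3), so the moment condition cannot be weakened. Nor can strict monotonicity be dropped from the Gaussian statement. Suppose there is one flat interval, in whose interior some coordinate of $\bar H$ is strictly increasing. That coordinate of $\Xi$ is nonnegative, nondegenerate and independent of $Z$. By Cram\'er's decomposition theorem the limit is then not Gaussian.
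\end{remark}

\begin{remark}\label{four}
PBM state the covariance as $A^{-1}\Sigma A^{-1}$, where $A=\E[\eta_0'(R^2)\Cov(X\mid R)]$. Since $J=-2A$, the correct covariance is one quarter of this. The factor $2$ appears in the computations for their Lemma G.3 but not in its conclusion.
\end{remark}

\section{Comparison with published simulations}\label{sec:sim}

We report no new simulations. Table 1 of PBM takes $\eta_0(t)=1/(1+0.1t)$, $X$ uniform on $[-3,3]^2$ and $\eps\sim N(0,0.01)$. This example satisfies all our assumptions. In it $\Sigma=0.03\,I_2$ and $J\approx0.20\,I_2$, so Theorem~\ref{thm:ssce} gives the variance $0.75$ for each coordinate. The table reports values from $0.73$ to $0.75$, whereas the formula discussed in Remark~\ref{four} gives $3.0$.

For the LSE, the rate in Theorem~\ref{thm:lse} suggests that $n\Var(\check\theta_1)$ grows like $n^{1/9}$. In the table it rises from $1.43$ to $1.82$ while $n$ grows thirtyfold. Growth this slow is hard to detect. Note also that $4/9\approx0.444$ is close to Tanaka's empirical exponent $0.45$.

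\section{Concluding remarks}\label{sec:end}

The SSCE attains the parametric rate with two error moments. The LSE misses that rate by a factor $n^{1/18}$ even in regular Gaussian models.

Theorems~\ref{thm:lse} and~\ref{thm:sim} do not cover heteroscedastic errors, and hence do not cover binary responses or current status data. They also leave out flat pieces of $g$ and dimensions above three. We have not tried to optimize the condition $q>18$, and we have no closed form for the covariance of $\zeta_r$.

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{ident} and preliminaries}

Fix $\theta\ne\theta_0$. Since $J$ is positive definite, there are interior points $x,x'$ of $\X$ with $R(x)=R(x')$, $g'(R(x))<0$ and $R_\theta(x)>R_\theta(x')$. Move $x$ slightly towards $\theta_0$, so that also $\mu(x)>\mu(x')$. Both strict inequalities persist on small neighbourhoods of $x$, $x'$ and $\theta$. A nonincreasing function of $R_\theta$ therefore differs from $\mu$ by a fixed amount throughout one of the neighbourhoods of $x$ and $x'$. Both have positive probability, and compactness finishes the proof. \qed

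\paragraph{Notation.} We write $P$, $\P_n$ and $\G_n=\sqrt n(\P_n-P)$ as in \cite{VW}. The letters $c,C$ denote positive constants that do not depend on $n$. Balls may be open, closed or empty. Let $L$ be a Lipschitz constant of $g$ on the relevant bounded range. For $j=0,1$, let $m^j_\theta$ be $\tilde m_\theta$ truncated to $[a_--j,a_++j]$.

Let $A^\theta_k$ index the $k$ sensors nearest to $\theta$, with ties broken by index. Put
\[
S^\theta_k=\sum_{i\in A_k^\theta}\eps_i,\qquad \Gamma_\theta(k)=\sum_{i\in A_k^{\theta_0}}\mu(X_i)-\sum_{i\in A_k^\theta}\mu(X_i)\ \ge0 .
\]
Order statistics are $1$-Lipschitz. Hence, with $R_{\theta,(k)}$ the $k$th smallest distance from $\theta$,
\begin{equation}\label{swap}
i\in A^\theta_k\,\triangle\,A^{\theta'}_k\quad\Longrightarrow\quad|R_\theta(X_i)-R_{\theta,(k)}|\le2|\theta-\theta'| .
\end{equation}

\paragraph{Level sets.} For any function $m$,
\begin{equation}\label{layer}
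\sum_i(Y_i-a_-)^2-\sum_i(Y_i-m(X_i))^2=2\int_\R\sum_i(Y_i-a)\big(\one\{m(X_i)>a\}-\one\{a<a_-\}\big)\,da .
\end{equation}
By the LCM characterization, $\{\tilde m_\theta>a\}$ maximizes $\sum_i(Y_i-a)\one_D(X_i)$ over balls $D$ centred at $\theta$. So $m^j_\theta$ is the least squares fit among nonincreasing functions of $R_\theta$ with values in $[a_--j,a_++j]$.

\paragraph{Uniform limit theorems.} Balls form a VC class. The functions $\phi(R_\theta)$, with $\theta\in\Theta$ and $\phi$ of bounded supremum and variation, therefore have a finite uniform entropy integral. So do their products with each other and with a fixed square integrable function \cite[Theorems 2.6.9 and 2.10.20]{VW}. All these classes are Donsker. Since the densities of the $R_\theta$ are uniformly bounded, such $\phi$ also satisfy
\begin{equation}\label{bv}
P|\phi(R_\theta)-\phi(R_{\theta'})|\le C|\theta-\theta'| .
\end{equation}

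\section{Two lemmas on maxima}

The first lemma says that a random walk looks typical near its maximum, whatever the drift. It is what keeps logarithmic factors out of the rate.

\begin{lemma}\label{univ}
Let $S$ be a two-sided random walk with i.i.d.\ centred increments distributed as $\eps$ in (B2). Let $d_k\in[-\infty,\infty)$ be nonrandom, and finite on a nonempty finite set. Let $\tau$ maximize $S_k+d_k$.

Divide $\mathbb Z$ into cells of $\ell$ consecutive integers. For each cell $I$, let $Z_I\ge0$ be a function of the increments within distance $2\ell$ of $I$, with $\|Z_I\|_q\le\sqrt\ell$. If $\ell\ge\ell_0$, the cell $I(\tau)$ containing $\tau$ satisfies $\|Z_{I(\tau)}\|_{16}\le C\sqrt\ell$. Here $\ell_0$ and $C$ depend only on $q$ and the law of $\eps$.
\end{lemma}

\begin{proof}
Consider only the cells on which the drift is somewhere finite, and let $k_I$ maximize the drift on $I$. For an integer $w\ge3\ell$, let $S^{I,w}$ be the walk with the increments in the window $(k_I-w,k_I+w]$ set to zero. Put
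\[
D_{I,w}=\max_k(S^{I,w}_k+d_k)-(S^{I,w}_{k_I}+d_{k_I}),\qquad N(y,w)=\sum_I\P(D_{I,w}\le y).
\]
Let $O_{I,w}$ be the largest absolute sum of increments over a subinterval of the window. Then $\|O_{I,w}\|_q\le C\sqrt w$, and $D_{I,w}$ is independent of the increments in the window. The definitions give three facts.
\begin{itemize}
\item[(a)] If $\tau\in I$, then $D_{I,w}\le2O_{I,w}$.
\item[(b)] If $w\le w'$, then $D_{I,w'}\le D_{I,w}+O_{I,w'}$.
\item[(c)] If $S_{k_I}-S_{k_I-w}$ and $S_{k_I}-S_{k_I+w}$ both exceed $D_{I,w}$, then $|\tau-k_I|<w$.
\end{itemize}
Fix $M\geq1$. For large $\ell$, the central limit theorem shows that both differences in (c) exceed $M\sqrt w$ with probability at least $c_M>0$. Since $\sum_I\P(|\tau-k_I|<w)\le3w/\ell$, we get $N(M\sqrt w,w)\le C_Mw/\ell$.

Let $\Lambda$ be the supremum of $\ell N(y,w)/y^2$ over $w\ge3\ell$ and $y\ge\sqrt w$. It is finite, because there are finitely many cells. Given such $y$ and $w$, put $w'=\lceil y^2\rceil$. Let $O$ have the law of $1+O_{I,w'}/\sqrt{w'}$, which does not depend on $I$. By (b) and independence,
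\[
N(y,w)\le\E N(\sqrt{w'}\,O,w')\le\frac{2y^2}\ell\big(C_M+\Lambda\,\E[O^2;O>M]\big).
\]
Choose $M$ so that the last expectation is at most $1/4$ for all $w'$. Then $\Lambda\le4C_M$.

Finally take $w=3\ell$ and $Z_I^*=\sqrt w+Z_I+2O_{I,w}$, which is independent of $D_{I,w}$. By (a),
\[
\E Z_{I(\tau)}^{16}\le\sum_{j\ge0}(2^{j+1}\sqrt w)^{16}\sup_I\P(Z_I^*\ge2^j\sqrt w)\,N(2^{j+1}\sqrt w,w)\le C\ell^8\sum_{j\ge0}2^{j(18-q)} .\qedhere
\]
\end{proof}

The second lemma is a two-point form of the limit theorem in \cite{AGP}.

\begin{lemma}\label{zoom}
For $j=1,2$, let $\tau_j$ maximize $B-\varphi_j$, where $\varphi_j$ is a strictly convex quadratic. Let $e\downarrow0$.
\begin{itemize}
\item[(i)] Almost surely, $(B(\tau_j)-B(\tau_j+u))/|u|\to\infty$ as $u\to0$.
\item[(ii)] If $u_e=o_p(1)$ and $B(\tau_j)-B(\tau_j+u_e)=O_p(\sqrt e)$, then $u_e=O_p(e)$.
\item[(iii)] The two processes $e^{-1/2}(B(\tau_j)-B(\tau_j+e\,\cdot))$ converge jointly in law, locally uniformly. Given $\tau_1=\tau_2$, the limit is $(\beta,\beta)$. Given $\tau_1\ne\tau_2$, it is a pair of independent copies of $\beta$.
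\end{itemize}
\end{lemma}

\begin{proof}
Let $\tau_I$ maximize $B$ on a compact interval $I$. Given $\tau_I$, the two paths $B(\tau_I)-B(\tau_I\pm\cdot)$ within $I$ are independent Brownian meanders \cite{Den}. The law of a meander is absolutely continuous with respect to that of a Bessel(3) process \cite{Imh}.

For a Bessel(3) process, (i) follows from time inversion and transience, and (ii) follows from scaling and transience. Its rescalings all have the same law. By Blumenthal's zero--one law they are asymptotically independent of any fixed event. These properties survive an absolutely continuous change of measure. Hence (i) and (ii) hold at $\tau_I$, and the rescaled process at $\tau_I$ converges to $\beta$ conditionally on any event of positive probability. For two disjoint intervals the same argument gives independent limits.

By the Cameron--Martin theorem, (i) also holds for $B-\varphi_j$ at its maximizer on every rational interval, and so at $\tau_j$. Since $\varphi_j$ is locally Lipschitz, (i) follows. Thus $\tau_j=\tau_I$ for all small rational intervals $I$ around $\tau_j$. Partition the probability space into countably many events on which $\tau_1=\tau_I$ and $\tau_2=\tau_{I'}$, with $I$ and $I'$ equal or disjoint. This gives (ii) and (iii).
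\end{proof}

By (i) and continuity of the argmax, $\pi(x)\to1$ as $x\to0$. Also $\pi(x)\le2\P(|\tau(0)|\ge|x|/2)$. Hence $0<\gamma<\infty$.

\section{Proof of Theorem~\ref{thm:lse}}

Put $\delta_n=n^{-4/9}$, $\delta_*=(\log n)^2/n$, $\theta_h=\theta_0+\delta_nh$ and $\omega(r)=\min(r-r_-,r_+-r)$. Define
\[
T_a^\theta(k)=\sum_{i\in A^\theta_k}(Y_i-a),\qquad M_a(\theta)=\max_{0\le k\le n}T^\theta_a(k),\qquad F(\theta)=\int_{a_-}^{a_+}M_a(\theta)\,da .
\]
Let $\tau_a(\theta)$ be the smallest maximizer of $T_a^\theta$. We write $\P_X$ and $\E_X$ for conditioning on the design, and put $F^c=F-\E_XF$.

\subsection{The design}

\begin{lemma}\label{design}
Let $V_\theta=-\nabla_\theta R_\theta$, and let $p_\theta(r,v)$ be the joint density of $(R_\theta,V_\theta)$.
\begin{itemize}
\item[(i)] $\lambda(r)\ge c\,\omega(r)^2$ on $(r_-,r_+)$.
\item[(ii)] Almost every $t\in(r_-,r_+)$ is \emph{regular}, meaning that as $y\to0$,
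\[
\sup_{|\theta-\theta_0|+|r-t|\le y}\int|p_\theta(r,v)-p_{\theta_0}(t,v)|\,dv=O(y^{9/10}).
\]
For $\theta,\theta'$ near $\theta_0$ and $R$ near $t$, we have $R_{\theta'}=R_\theta-(\theta'-\theta)^\top V_\theta+O(|\theta'-\theta|^2)$.
\item[(iii)] For a suitable $C$, the following event $\mathcal E_n$ has probability tending to one: for every difference $D$ of two balls,
\[
|\P_nD-PD|\le C\big(\sqrt{PD\,\log n/n}+\log n/n\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Join the centre of a fixed ball in $\X$ by segments to points of $\X$ where $R=r_-$ and $R=r_+$. By convexity, the point of this path at which $R=r$ is the centre of a ball of radius $c\,\omega(r)$ contained in $\X$. Hence $\lambda(r)\ge c\,\omega(r)^{d-1}$, and $d\le3$.

(ii) We have $p_\theta(r,v)=r^{d-1}f(\theta+rv)$. The integrand is $O(y)$ unless $\theta_0+tv$ is within $Cy$ of $\partial\X$. Let $s(t,y)$ be the measure of the exceptional $v$. Then $\int s(t,y)t^{d-1}dt\le Cy$. So $\sum_j2^{9j/10}s(t,2^{-j})<\infty$ for almost every $t$. The last claim is Taylor's formula.

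(iii) This is the relative deviation inequality for VC classes \cite{Vap}.
\end{proof}

On $\mathcal E_n$, a spherical shell of width $\delta\ge\delta_*$ holds at most $Cn\delta$ sensors. Suppose that $\theta,\theta'$ are within $\rho$ of $\theta_0$, that $|\theta-\theta'|\le\delta$, and that $\delta_*\le\delta\le2\rho$. Then \eqref{swap} gives, with $\ell=\lceil Cn\delta\rceil$ and for all $k$,
\begin{equation}\label{disp}
A^\theta_{k-\ell}\subset A^{\theta'}_k\subset A^\theta_{k+\ell},\qquad|\Gamma_\theta(k)-\Gamma_{\theta'}(k)|\le C\ell\rho .
\end{equation}
For the second bound, note that $\mu$ varies by at most $C\rho$ over $A_k^\theta\triangle A_k^{\theta'}$. The statement \eqref{disp} is symmetric in $\theta$ and $\theta'$, and it needs the shell counts around only one of them.

We also need a localization bound. Suppose all sensors outside $A^\theta_{k_0}$ have $\mu\le a-x$. If $\tau_a(\theta)\ge k_0+N$, then $S^\theta_{k_0+j}-S^\theta_{k_0}\ge jx$ for some $j\ge N$. Doob's inequality for reverse martingales gives
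\begin{equation}\label{loc}
\P_X(\tau_a(\theta)\ge k_0+N)\le C(x\sqrt N)^{-q}.
\end{equation}
The same bound holds for $\tau_a(\theta)\le k_0-N$ if $\mu\ge a+x$ on $A^\theta_{k_0}$.

\subsection{Reduction to $F$}

\begin{lemma}\label{reduce}
Uniformly in $\theta\in\Theta$, $L_n(\theta)=\sum_i(Y_i-a_-)^2-2F(\theta)+o_p(n^{1/9})$. Moreover, $\check\theta\to\theta_0$ in probability.
\end{lemma}

\begin{proof}
Apply \eqref{layer} to $\tilde m_\theta$. On $\mathcal E_n$ a tie involves at most $C\log^2n$ sensors, and $\max_i|\eps_i|=o_p(n^{1/q})$. So the levels in $[a_-,a_+]$ contribute $2F(\theta)+o_p(n^{1/9})$.

Let $U$ be the largest value of $|D|^{-1/2}|\sum_{i\in D}\eps_i|$ over nonempty index sets $D$ cut out by balls or their complements. There are polynomially many such sets. Truncation at $n^{1/q}$ and Bernstein's inequality give $U=O_p(n^{1/q}\log n)$.

For a level at distance $s$ from $[a_-,a_+]$, the integrand in \eqref{layer} lies between $0$ and $\max_{k\le n}(U\sqrt k-sk)$. This maximum is at most $\min(U\sqrt n,U^2/s)$, and it vanishes for $s\ge U$. These levels therefore contribute $O_p(n^{2/q}\log^3n)=o_p(n^{1/9})$.

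The same expansion holds for the sum of squares of $m_\theta^0$. Hence $\P_n(Y-m^0_{\check\theta})^2\le\P_n\eps^2+o_p(1)$. The uniform law of large numbers and Lemma~\ref{ident} give consistency.
\end{proof}

\subsection{The conditional mean}

\begin{lemma}\label{mean}
Consider any sequence of designs in $\mathcal E_n$. Let $\theta=\theta_0+\rho h_n$, where $n^{-1/2}\le\rho=\rho_n\to0$ and $h_n\to h$. For regular $t$ and $a=g(t)$,
\[
\frac{\E_X[M_a(\theta)-M_a(\theta_0)]}{n\rho^2}\to-\tfrac12|g'(t)|\,\lambda(t)\Var(h^\top V\mid R=t).
\]
The left side is bounded uniformly in $t$.
\end{lemma}

\begin{proof}
Given the design, the errors are i.i.d.\ in either ordering. So $T_a^\theta$ has the same law as $T_a^{\theta_0}-\Gamma_\theta$. Evaluating each of $T_a^{\theta_0}$ and $T_a^{\theta_0}-\Gamma_\theta$ at the maximizer of the other gives
\[
-\E_X\Gamma_\theta(\tau_a(\theta_0))\le\E_X[M_a(\theta)-M_a(\theta_0)]\le-\E_X\Gamma_\theta(\tau_a(\theta)).
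\]
By \eqref{disp}, $\Gamma_\theta\le Cn\rho^2$. By \eqref{loc}, both maximizers, divided by $n$, tend in probability to $\P(R\le t)$. It remains to evaluate $\Gamma_\theta(k)$ when $k/n\to\P(R\le t)$.

Let $D$ be the closed ball about $\theta_0$ with radius $r=R_{\theta_0,(k)}$. Let $D'$ be the closed ball about $\theta$ with radius $R_{\theta,(k)}=r+\rho b_n$. Then $r\to t$, and along a subsequence $b_n\to b$. By Lemma~\ref{design}(ii), $D'$ is given by $R\le r+\rho(b+h^\top V+o(1))$.

Apart from ties, the two balls contain equally many sensors. So $\mathcal E_n$ gives $PD'-PD=o(\rho)$, which forces $b=-\E(h^\top V\mid R=t)$. It also follows that, up to $O(\rho\log^2n)$,
\[
\Gamma_\theta(k)=n\P_n\big(|\mu-g(r)|\one_{D\triangle D'}\big)=n\int|g'(s)|\,\P_nD_s\,ds .
\]
Here $D_s=\{R\le s\}\setminus D'$ for $s<r$, and $D_s=D'\setminus\{R\le s\}$ for $s>r$. These sets have probability $O(\rho)$, and they are empty unless $|s-r|\le C\rho$. Replacing $\P_n$ by $P$ therefore costs $o(n\rho^2)$. By regularity, the result is
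\[
\tfrac12n\rho^2\big(|g'(t)|\lambda(t)\,\E[(b+h^\top V)^2\mid R=t]+o(1)\big).\qedhere
\]
\end{proof}

Substitute $a=g(t)$ and use dominated convergence. On $\mathcal E_n$, uniformly over any shrinking neighbourhood of $\theta_0$, we obtain
\begin{equation}\label{drift}
\E_X[F(\theta)-F(\theta_0)]=-\tfrac n2(1+o(1))\,(\theta-\theta_0)^\top\mathcal I(\theta-\theta_0)+O(1).
\end{equation}
The term $O(1)$ accounts for $|\theta-\theta_0|\le n^{-1/2}$.

\subsection{Fluctuations and the rate}

\begin{lemma}\label{fluct}
Let $\theta,\theta',\delta,\rho$ be as in \eqref{disp}, and put $\Lambda=\sqrt{n\delta}+n\delta\rho$. On $\mathcal E_n$ the following bounds hold, with norms conditional on the design.
\begin{itemize}
\item[(i)] For every $a$, both $(T_a^\theta-T_a^{\theta'})(\tau_a(\theta))$ and $M_a(\theta)-M_a(\theta')$ have $L_{16}$ norm at most $C\Lambda$. This remains true if the maxima are restricted to a given set of ranks.
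\item[(ii)] $\|F^c(\theta)-F^c(\theta')\|_8\le C(n^{-1/6}+n^{1/6}\rho)\Lambda$.
\item[(iii)] Suppose $\rho=O(\delta_n)$, and integrate in $F$ only over the levels $g(t)$ with $\omega(t)\le\kappa$. Then the bound in (ii) improves to $(C\kappa^{1/6}+o(1))n^{-1/6}\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Order the errors by distance from $\theta$, and extend them to a two-sided i.i.d.\ sequence. Put $Z_I=\max_{k\in I\cap[0,n]}|S_k^\theta-S_k^{\theta'}|$. By \eqref{disp}, $Z_I$ depends only on errors with ranks within $2\ell$ of $I$. It is at most a sum of $O(\ell)$ errors, in absolute value, plus the oscillations of the two walks over $I$. Hence $\|Z_I\|_q\le C\sqrt\ell$.

Lemma~\ref{univ} and the bound on $\Gamma$ in \eqref{disp} give the first claim. The second follows, because $M_a(\theta)-M_a(\theta')$ lies between the values of $T_a^\theta-T_a^{\theta'}$ at the two maximizers. Restricting the ranks amounts to giving the other ranks drift $-\infty$.

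(ii) Let $N=\lceil n^{1/3}\rceil$. Put $s_b=r_-+\frac12(r_+-r_-)(b/N)^{3/5}$ for $0\le b\le N$, and extend symmetrically to $s_{2N}=r_+$. The widths $w_b=s_b-s_{b-1}$ satisfy
\begin{equation}\label{widths}
cn^{-1/3}\le w_b\le Cn^{-1/5},\qquad\sum_bw_b^2\le Cn^{-1/3},\qquad n\,\omega(s_{b-1})^2w_b^3\ge c\quad(b\ge2).
\end{equation}
Let block $b$ consist of the sensors with $s_{b-1}\le R<s_b$. Put $\Delta_a=M_a(\theta)-M_a(\theta')$. Let $\Delta_a^{(b)}$ be its value after the errors in block $b$ are resampled. Burkholder's inequality for the martingale that reveals the blocks in turn gives
\begin{equation}\label{ES}
\|F^c(\theta)-F^c(\theta')\|_8^2\le C\sum_b\Big(\int_{a_-}^{a_+}\|\Delta_a-\Delta_a^{(b)}\|_8\,da\Big)^2 .
\end{equation}

There are four maximizing sets $A_\tau$, one for each centre and each error vector. If all four miss block $b$, then resampling changes neither maximum. If all four contain the block, it shifts both maxima equally. In either case $\Delta_a=\Delta_a^{(b)}$.

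Take $a=g(s_{b-1})+x\le a_+$, and suppose that $y=x/(2L)\ge w_b+4\rho$. The Lipschitz bound gives $y\le(s_{b-1}-r_-)/2$; in particular $b\ge2$. Let $k_0$ count the sensors with $R_\theta\le s_{b-1}-y+\rho$. All other sensors have $\mu\le a-x/2$.

If the maximizing set for $\theta$ meets block $b$, it contains $A^\theta_{k_0}$ and also the disjoint shell $\{s_{b-1}-y+2\rho<R<s_{b-1}-2\rho\}$. This shell has width at least $w_b$, and $\omega\ge\omega(s_{b-1})/2$ on it. By Lemma~\ref{design} and \eqref{widths}, it holds at least $cw_b^{-2}$ sensors. So \eqref{loc} bounds the probability of meeting the block by $C(w_b/x)^q$.

The same applies to the other three sets. Levels below $g(s_b)$ are treated symmetrically. H\"older's inequality, part (i) and $q/16>9/8$ now give
\[
\|\Delta_a-\Delta_a^{(b)}\|_8\le C\Lambda\min\Big\{1,\Big(\frac{w_b+\rho}{|a-g(s_b)|}\Big)^{9/8}\Big\}.
\]
The integral in \eqref{ES} is thus at most $C\Lambda(w_b+\rho)$, and (ii) follows from \eqref{widths}.

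(iii) Now $\rho\le Cw_b$. The blocks with $\omega(s_b)\le2\kappa$ have $\sum w_b^2\le(C\kappa^{1/3}+o(1))n^{-1/3}$. For the other blocks, $|a-g(s_b)|\ge c_\kappa$ at all retained levels. They contribute at most $C_\kappa\Lambda^2\sum_bw_b^{9/4}=o(n^{-1/3}\Lambda^2)$ to \eqref{ES}.
\end{proof}

Put $\psi(\rho)=(n^{-1/6}+n^{1/6}\rho)(\sqrt{n\rho}+n\rho^2)$. Chain over the ball of radius $\rho$ about $\theta_0$, using nets of mesh $2^{-j}\rho$ down to mesh $\delta_*$. Level $j$ has at most $C2^{3j}$ links, each of $L_8$ norm at most $C2^{-j/2}\psi(\rho)$. The largest link therefore has norm at most $C2^{-j/8}\psi(\rho)$.

Below mesh $\delta_*$, \eqref{disp} bounds the increments of $F$ by $C(1+\max_i|\eps_i|)\log^2n$, which has mean $o(n^{1/9})$. So on $\mathcal E_n$,
\begin{equation}\label{chain}
\E_X\sup_{|\theta-\theta_0|\le\rho}|F^c(\theta)-F^c(\theta_0)|\le C\psi(\rho)+o(n^{1/9}).
\end{equation}
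Since $\psi(\delta_n)\asymp n^{1/9}$, the same chain shows that
\[
G_n(h)=n^{-1/9}\big(F^c(\theta_h)-F^c(\theta_0)\big)
\]
is asymptotically equicontinuous on bounded sets.

We can now bound the rate. Lemma~\ref{reduce} gives $F(\check\theta)\ge F(\theta_0)-o_p(n^{1/9})$. The maximal inequality for VC classes gives $\E\sup_{\theta,k}|S_k^\theta|=O(\sqrt n)$, so $\sup_\theta|F^c(\theta)|=O_p(\sqrt n)$. Together with consistency and \eqref{drift}, this yields $|\check\theta-\theta_0|=O_p(n^{-1/4})$.

Next apply \eqref{drift}, \eqref{chain} and Markov's inequality on shells with dyadic radii $\rho\in[M\delta_n,n^{-1/5}]$. Over these radii,
\[
\sum_\rho\frac{\psi(\rho)+n^{1/9}}{n\rho^2}\le CM^{-3/2}+o(1).
\]
Letting $M\to\infty$ shows that
\begin{equation}\label{rate}
|\check\theta-\theta_0|=O_p(n^{-4/9}).
\end{equation}

\subsection{The local limit at two nearby levels}

Define
\[
\Delta_t(h)=(n\delta_n)^{-1/2}\big(M_{g(t)}(\theta_h)-M_{g(t)}(\theta_0)\big).
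\]
Fix $h_0$, put $\theta'=\theta_{h_0}$, and let $\mathcal R$ be generated by the distances $R_{\theta'}(X_i)$. There are $\mathcal R$-measurable events, of probability tending to one, on which $\P(\mathcal E_n\mid\mathcal R)\to1$ uniformly. We condition on an arbitrary sequence of distances in these events.

The shell counts about $\theta'$ then satisfy the inequality defining $\mathcal E_n$. So \eqref{disp} and Lemma~\ref{fluct}(i) hold for the pair $\theta_h,\theta'$, whatever the directions $V_i=V_{\theta'}(X_i)$ may be. Given $\mathcal R$, the directions are independent of each other and of the errors.

\begin{lemma}\label{local}
Let $t$ be regular and $x\in\R$. Put $t_n=t+xn^{-1/3}$ and $c_t=(4\sigma^2/(g'(t)^2\lambda(t)))^{1/3}$. Conditionally on $\mathcal R$, in the sense of finite-dimensional distributions in $h$,
\[
\big(\Delta_t(h)-\Delta_t(h_0),\ \Delta_{t_n}(h)-\Delta_{t_n}(h_0)\big)\xrightarrow{D}\sigma\lambda(t)^{1/2}\big(\zeta_t(h-h_0),\ \zeta'_t(h-h_0)\big).
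\]
Here $\zeta_t'=\zeta_t$ with probability $\pi(x/c_t)$, and otherwise $\zeta'_t$ is an independent copy. The choice between the two is independent of the copies.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(t)$, $a=g(t_n)$ and $e=n^{-1/9}$. Then $n^{1/3}\sqrt e=\sqrt{n\delta_n}=n^{5/18}$. The level $g(t)$ is the case $x=0$.

\emph{Step 1: the maximizers.} Let $k_t$ count the sensors with $R_{\theta'}\le t$, and put $u_k=(k-k_t)/(\lambda n^{2/3})$. By the strong approximation of \cite{KMT}, we may construct the errors together with a Brownian motion $B$, independently of the design, so that
\begin{equation}\label{kmt}
\max_k\big|S_k^{\theta'}-S^{\theta'}_{k_t}-\sigma\sqrt\lambda\,n^{1/3}B(u_k)\big|=O_p(n^{1/q}).
\end{equation}
Since also $\Gamma_{\theta'}=O(n^{1/9})$, we have, uniformly in $k$,
\[
n^{-1/3}\big(T_a^{\theta'}(k)-T_a^{\theta'}(k_t)\big)=\sigma\sqrt\lambda\,B(u_k)-\varphi_n(u_k)+o_p(\sqrt e).
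\]
Here $\varphi_n$ linearly interpolates $n^{-1/3}$ times the partial sums of $a-\mu(X_i)$, taken in order of increasing $R$ and normalized to vanish at $k_t$. It is convex. On $\mathcal E_n$, regularity shows that it converges locally uniformly to $\varphi(u)=\frac12|g'(t)|\lambda\,((u-x)^2-x^2)$.

Let $\tau$ maximize $\sigma\sqrt\lambda B-\varphi$. By Brownian scaling, the maximizers for the two levels coincide with probability $\pi(x/c_t)$.

By Lemma~\ref{fluct}(i), the rank $\tau_a(\theta_h)$ maximizes $T_a^{\theta'}$ up to $O_p(n^{5/18})$. Its rescaled position $u$ therefore satisfies
\[
\sigma\sqrt\lambda\,(B(\tau)-B(u))\le\varphi_n(\tau)-\varphi_n(u)+O_p(\sqrt e).
\]
Convexity of $\varphi_n$ and the sublinear growth of $B$ give $u\to\tau$ in probability. The right side is then at most $O_p(|u-\tau|+\sqrt e)$. Lemma~\ref{zoom}(i) and (ii) now give $u-\tau=O_p(e)$.

Put $k^*=k_t+\lfloor\lambda n^{2/3}\tau\rfloor$ and $r^*=R_{\theta',(k^*)}$. These depend only on $\mathcal R$ and $B$, and $r^*=t+O_p(n^{-1/3})$. We have shown that the optimal ball about $\theta_h$ has radius $r^*+O_p(\delta_n)$.

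\emph{Step 2: the process near the maximizer.} Put $z_i=(R_{\theta'}(X_i)-r^*)/\delta_n$, $b=h-h_0$ and $\varsigma=\sigma\sqrt{\lambda n\delta_n}$. Define
\[
U_n(s,h)=\varsigma^{-1}\sum_i(Y_i-a)\big(\one\{R_{\theta_h}(X_i)\le r^*+\delta_ns\}-\one\{z_i\le0\}\big).
\]
Then $\varsigma^{-1}(M_a(\theta_h)-T_a^{\theta'}(k^*))=\sup_sU_n(s,h)$. By Step 1, the supremum is attained at some $s=O_p(1)$.

For bounded $s$, only the $O(n\delta_n)$ sensors with $|z_i|\le C$ contribute. Since $\sqrt n=o(n\delta_n)$, Kolmogorov's maximal inequality for the partial sums of $\eps_i^2-\sigma^2$ and the shell counts show that, locally uniformly in $z<z'$,
\begin{equation}\label{lln}
\varsigma^{-2}\sum_i\eps_i^2\,\one\{z<z_i\le z'\}\to z'-z\quad\text{in probability}.
\end{equation}

We make three replacements in the sum defining $U_n$. Each costs $o_p(n^{5/18})$, uniformly over bounded $s$.
\begin{itemize}
\item Replace $Y_i-a$ by $\eps_i$. This costs $O_p(n\delta_n\,n^{-1/3})=O_p(n^{2/9})$.
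\item Replace the first indicator by $\one\{z_i\le s+b^\top V_i\}$. By Lemma~\ref{design}(ii) and (iii), this affects $O_p(n\delta_n^2)$ terms. It costs $O_p(n^{1/9+1/q})$.
\item Replace $V_i$ by a maximally coupled $\tilde V_i\sim\nu_t$, with the coupling independent of $B$ and the errors. By regularity, each relevant pair differs with conditional probability $O_p(n^{-3/10})$. This costs $O_p(n^{5/9-3/10})$.
\end{itemize}
Put $p_i(s)=\nu_t\{v:z_i\le s+b^\top v\}$. Up to $o_p(1)$, $U_n(s,h)$ equals
\[
\varsigma^{-1}\sum_i\eps_i\big(\one\{z_i\le s+b^\top\tilde V_i\}-p_i(s)\big)+\int\varsigma^{-1}\sum_i\eps_i\big(\one\{z_i\le s+b^\top v\}-\one\{z_i\le0\}\big)\,\nu_t(dv).
\]

Given $\mathcal R$, $B$ and the errors, the first term is a centred weighted empirical process of independent variables. Its weights are uniformly small and satisfy \eqref{lln}. By \cite[Theorem 2.11.1]{VW} it converges to $W_t(s,b)$, locally uniformly in $s$ and jointly for finitely many $b$. The limit does not depend on the conditioning variables.

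The second term is a function of the conditioning variables. The threshold $z_i\le z$ corresponds to the rank $k^*+\lambda n\delta_n(z+o_p(1))$. By \eqref{kmt} and Lemma~\ref{zoom}(iii), this term converges to $-\int\beta(s+b^\top v)\,\nu_t(dv)$, independently of $W_t$.

Since the maximizing $s$ is tight, $\sup_sU_n(s,h)$ converges to $\zeta_t(b)$, which is therefore finite. Also $\zeta_t(0)=0$.

If the two levels have the same $\tau$, their processes $U_n$ agree after the first replacement. If not, they eventually involve disjoint sets of sensors. Their Gaussian parts are then conditionally independent, and Lemma~\ref{zoom}(iii) makes their Bessel parts independent.
\end{proof}

The lemma can be applied with base point $0$ or with base point $h_0$. Comparing the two unconditional limits gives
\begin{equation}\label{stat}
\zeta_t(h)-\zeta_t(h_0)\overset{D}{=}\zeta_t(h-h_0).
\end{equation}
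Lemma~\ref{fluct}(i) gives $\lambda(t)\Var\zeta_t(h)\le C|h|$. Also $\lambda^{-1/3}\le C\omega^{-2/3}$ is integrable. So $K$ is finite, and $K(h,h)\le C|h|$.

\subsection{Summing over levels}

Take $h_0=0$ and fix a small $\kappa>0$. Constants may now depend on $\kappa$ and $h$. The levels with $\omega(t)\ge\kappa$ contribute to $G_n(h)$ the amount
\[
G_n^\kappa(h)=n^{1/6}\int_{\omega(t)\ge\kappa}\big(\Delta_t(h)-\E_X\Delta_t(h)\big)|g'(t)|\,dt .
\]
The centring term here is bounded, by \eqref{disp}. On $\mathcal E_n$ it converges to a constant, by Lemma~\ref{mean}. We may therefore replace $\E_X$ by $\E(\cdot\mid\mathcal R)$ at a cost of $o_p(1)$. From now on, moments are conditional on $\mathcal R$.

For $1\le w\le cn^{1/3}$, define $\Delta_t^w$ like $\Delta_t$, but with both maxima restricted to $|k-k_t|\le wn^{2/3}$. Beyond rank $k_t+wn^{2/3}/2$ in either ordering, we have $\mu\le g(t)-cwn^{-1/3}$. A symmetric statement holds on the other side. So \eqref{loc} shows that $\Delta_t^w\ne\Delta_t$ with probability at most $Cw^{-3q/2}$. With Lemma~\ref{fluct}(i) and H\"older's inequality, this gives
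\begin{equation}\label{trunc}
\|\Delta_t(h)-\Delta_t^w(h)\|_4\le Cw^{-3}.
\end{equation}

By \eqref{disp}, $\Delta^w_t(h)$ depends only on the pairs $(V_i,\eps_i)$ whose rank about $\theta_0$ is within $wn^{2/3}+Cn\delta_n$ of $k_t$. Thus $\Delta_t^w$ and $\Delta_s^w$ are independent when $|t-s|\ge Cwn^{-1/3}$. Taking $w$ proportional to $|x|$ in \eqref{trunc} gives
\[
\big|\Cov\big(\Delta_t(h),\Delta_{t+xn^{-1/3}}(h')\big)\big|\le C(1+|x|)^{-3}
\]
when both radii have $\omega\ge\kappa$. By Lemma~\ref{local} and the $L_{16}$ bound, for regular $t$ this covariance tends to $\sigma^2\lambda(t)\pi(x/c_t)\Cov(\zeta_t(h),\zeta_t(h'))$. Dominated convergence in $(t,x)$ yields
\[
\Cov\big(G_n^\kappa(h),G_n^\kappa(h')\big)\to\gamma\sigma^2\int_{\omega(t)\ge\kappa}g'(t)^2\lambda(t)\,c_t\Cov\big(\zeta_t(h),\zeta_t(h')\big)\,dt .
\]
This is \eqref{K} with the integral restricted to $\omega\ge\kappa$.

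Now take $w=n^{1/15}$. By \eqref{trunc}, replacing $\Delta_t$ by $\Delta^w_t$ changes $G^\kappa_n$ by $O(n^{1/6-1/5})$ in $L_2$. Cut the range of $t$ into intervals of length $Cwn^{-1/3}$. Any linear combination of values of the modified process is then a sum of $O(n^{4/15})$ centred $1$-dependent terms, each of $L_3$ norm $O(n^{-1/10})$. The sum of their third absolute moments is $O(n^{-1/30})$. The central limit theorem for $1$-dependent arrays \cite{CS} therefore applies.

Let $\kappa\to0$, using Lemma~\ref{fluct}(iii). The finite-dimensional distributions of $G_n$ converge to those of $G$. By equicontinuity, $G$ has a continuous version and $G_n$ converges weakly to it, uniformly on bounded sets. With \eqref{drift},
\[
n^{-1/9}\big(F(\theta_h)-F(\theta_0)\big)\xrightarrow{D}G(h)-\tfrac12h^\top\mathcal Ih .
\]

It remains to check the properties of $G$. Its increments are stationary by \eqref{stat}. Brownian scaling of $W_r$ and $\beta$ in \eqref{zeta} gives $K(ch,ch)=cK(h,h)$ for $c>0$, and stationarity extends this to $|c|$.

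For $h\neq0$, taking $s=0$ in \eqref{zeta} gives $\zeta_r(h)\ge W_r(0,h)-\int\beta(h^\top v)\nu_r(dv)$. The variable $W_r(0,h)$ is normal and independent of $\beta$. It is nondegenerate whenever $\Var(h^\top V\mid R=r)>0$, which holds on a set of $r$ of positive measure. For these $r$, $\zeta_r(h)$ is unbounded above and so is not constant. Hence $K(h,h)>0$.

By scaling and the Borel--Cantelli lemma, $G(h)=o(|h|^2)$ at infinity. The maximizer in \eqref{lselimit} therefore exists. It is unique because the increments of $G$ are nondegenerate \cite[Lemma 2.6]{KP}. It is nonzero because, along a line through the origin, $G$ is a multiple of Brownian motion. Lemma~\ref{reduce}, \eqref{rate} and the argmax theorem \cite[Theorem 2.7]{KP} now give \eqref{lselimit}. \qed

\section{Proof of Theorem~\ref{thm:sim}}

The covariance $K$ and the matrix $\mathcal I$ do not change when $X$ is rescaled, so assume $|X|\le1$. Put $R_\alpha(x)=\alpha^\top x$, and replace balls by half-spaces. The preceding proof used only the following properties of the index:
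\begin{itemize}
\item it is $1$-Lipschitz in the parameter, and it has uniformly bounded densities;
\item its sublevel sets form a VC class;
\item the conclusions of Lemmas~\ref{ident} and~\ref{design} hold;
\item $V$ is bounded, and $h^\top V$ is conditionally nondegenerate for $h\ne0$;
\item the parameter has dimension at most three.
\end{itemize}
Only the third property needs comment.

The proof of Lemma~\ref{ident} applies when $\alpha\ne\pm\alpha_0$, with $x$ moved in the direction $-\alpha_0$. For $\alpha=-\alpha_0$, any two interior points with $\mu(x)>\mu(x')$ will do. The proofs of Lemma~\ref{design}(i) and (iii) are unchanged.

For Lemma~\ref{design}(ii), use the $1$-Lipschitz chart $\alpha(\theta)=(\alpha_0+\theta)/|\alpha_0+\theta|$, with $\theta\in\alpha_0^\perp$ near $0$. The map $x\mapsto(R_\theta(x),V_\theta(x))$ is linear, invertible and smooth in $\theta$. At $\theta=0$ it equals $(R,V)$. So $p_\theta$ is $f$ composed with a smoothly varying linear map, times a smooth Jacobian, and the same proof applies. Finally, $\alpha(\theta)-\alpha_0=\theta+O(|\theta|^2)$. \qed

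\section{Proof of Theorem~\ref{thm:ssce}}

Write $e_\theta=Y-\tilde m_\theta$ for the residuals.

\subsection{Truncation}

We claim that
\begin{equation}\label{clip}
\sup_{\theta\in\Theta}\P_n|\tilde m_\theta-m_\theta^1|=o_p(n^{-1/2}).
\end{equation}
The set $D=\{\tilde m_\theta>a_++1\}$ is a ball, and the residuals sum to zero on it. So
\[
\P_n(\tilde m_\theta-a_+-1)_+=\P_n(Y-a_+-1)\one_D\le\P_n\eps\one_D-\P_nD .
\]
The left side is nonnegative. Hence $\P_nD=O_p(n^{-1/2})$, and so $P\eps^2\one_D=o_p(1)$, uniformly in $\theta$. Asymptotic equicontinuity then gives $\P_n\eps\one_D=o_p(n^{-1/2})$. The lower tail is treated in the same way, using complements of balls. This proves \eqref{clip}.

\subsection{Existence and consistency}

The isotonic fit satisfies $\P_ne_\theta R_\theta^2\ge0$. It also satisfies $\P_ne_\theta\phi(\tilde m_\theta)=0$ for every function $\phi$.

For $a\in[a_-,a_+]$, let $r(a)$ be the smallest solution in $[r_-,r_+]$ of $g(r)=a$. Put $r(a)=r_-$ for $a>a_+$ and $r(a)=r_+$ for $a<a_-$. Let $a^0$ be $a$ truncated to $[a_-,a_+]$. Since $g$ is nonincreasing and $L$-Lipschitz,
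\[
(\mu-a)(R^2-r(a)^2)\le-L^{-2}|\mu-a^0|^3 .
\]
The difference $R^2-R_\theta^2-2(\theta-\theta_0)^\top X$ is constant. Therefore
\[
2(\theta-\theta_0)^\top\MM_n(\theta)\le\P_ne_\theta\big(R^2-r(\tilde m_\theta)^2\big)\le\P_n\eps\big(R^2-r(\tilde m_\theta)^2\big)-L^{-2}\P_n|\mu-m^0_\theta|^3 .
\]
The first term on the right is uniformly $o_p(1)$, because $r(\tilde m_\theta)$ is a bounded monotone function of $R_\theta$. By Lemma~\ref{ident}, for each $\kappa>0$ there is $c_\kappa>0$ such that, with probability tending to one,
\begin{equation}\label{inward}
(\theta-\theta_0)^\top\MM_n(\theta)\le-c_\kappa\quad\text{for all }\theta\in\Theta\text{ with }|\theta-\theta_0|\ge\kappa .
\end{equation}

For existence we use the smoothing argument of \cite{BGH,PBM}. Convolve $\MM_n$ with a nonnegative kernel of small compact support. By \eqref{inward}, the smoothed field points inwards on the sphere of radius $2\kappa$ about $\theta_0$. It has a zero inside, by Brouwer's theorem. Any limit point of these zeros, as the support shrinks, is a zero crossing.

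For consistency, recall that $m_\theta^1$ is the $L_2(\P_n)$ projection of $Y$ on a bounded convex set. For $|\theta-\theta'|\le y$, \eqref{bv} shows that the two sets are within Hausdorff distance $Cy^{1/2}+o_p(1)$, uniformly. The two projections are then within $Cy^{1/4}+o_p(1)$. By \eqref{clip}, so are $\MM_n(\theta)$ and $\MM_n(\theta')$. Thus $\MM_n(\hat\theta)=o_p(1)$ at every zero crossing, and \eqref{inward} gives $\hat\theta\to\theta_0$ in probability.

\subsection{Expansion of the score}

Fix $\rho_n\to0$ and write $\rho=|\theta-\theta_0|$. All statements below are uniform over $\rho\le\rho_n$. Put $X_\theta^\circ=X-H_\theta(R_\theta)$. By \eqref{clip},
\begin{equation}\label{split}
\MM_n(\theta)=\P_n\eps X_\theta^\circ+\P_n(\mu-m_\theta^1)X_\theta^\circ+\P_ne_\theta H_\theta(R_\theta)+o_p(n^{-1/2}).
\end{equation}

\emph{The first term.} Translation is continuous in $L_1$, so $f(\theta+\cdot)\to f(\theta_0+\cdot)$ in $L_1$. In polar coordinates this shows that $P|H_\theta(R_\theta)-H_{\theta_0}(R_\theta)|\to0$. With \eqref{bv} it follows that $X_\theta^\circ\to X^\circ_{\theta_0}$ boundedly in probability. By (A4) and asymptotic equicontinuity, the first term is $n^{-1/2}(Z_n+o_p(1))$, where $Z_n=\G_n\eps X^\circ_{\theta_0}$.

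\emph{The second term.} Comparing $m^1_\theta$ with the competitor $g(R_\theta)$ shows that $P(\mu-m_\theta^1)^2=o_p(1)$. So $\P_n$ can be replaced by $P$ at a cost of $o_p(n^{-1/2})$. Since $X^\circ_\theta$ is orthogonal to all functions of $R_\theta$,
\[
P(\mu-m^1_\theta)X_\theta^\circ=P\big(g(R)-g(R_\theta)\big)X_\theta^\circ=-J(\theta-\theta_0)+o(\rho).
\]
The last step uses dominated convergence, $X^\circ_{\theta_0}=R(V-\E(V\mid R))$, and $g(R)-g(R_\theta)=g'(R)(\theta-\theta_0)^\top V+o(\rho)$.

\emph{The third term.} Let $C_\theta$ linearly interpolate the points $(k/n,\ n^{-1}\sum_{i\in A_k^\theta}Y_i)$. Put
\[
D_\theta=\mathrm{LCM}(C_\theta)-C_\theta,\qquad H_{n,\theta}(p)=H_\theta(R_{\theta,(\lceil np\rceil)}).
\]
Almost surely no sphere contains $d+2$ sensors, and $\max_i|Y_i|=o_p(\sqrt n)$. So ties are negligible, and summation by parts gives
\begin{equation}\label{parts}
\P_ne_\theta H_\theta(R_\theta)=\int_0^1D_\theta\,dH_{n,\theta}+o_p(n^{-1/2}).
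\end{equation}

We now expand $C_\theta$. By \eqref{swap}, $\max_k|A_k^\theta\triangle A_k^{\theta_0}|=o_p(n)$, and hence $\max_k\Gamma_\theta(k)=o_p(n\rho)$. Asymptotic equicontinuity gives $\max_k|S_k^\theta-S_k^{\theta_0}|=o_p(\sqrt n)$. Let $W_n$ interpolate the points $(k/n,\ n^{-1/2}S_k^{\theta_0})$. The function $Q$ is continuous, because the support of $R$ is an interval, so the empirical quantile function $Q_n$ converges to it uniformly. Hence $(Z_n,W_n)\xrightarrow{D}(Z,W)$.

Put $\Phi(p)=\int_0^pg\circ Q=\min_a\{P(\mu-a)_++ap\}$. The noiseless version $\Phi_n$ of $C_{\theta_0}$ is given by the same minimum, with $\P_n$ in place of $P$. The two minima are attained at $g(Q(p))$ and $g(Q_n(p))$. Evaluating each objective at both points gives
\[
\sqrt n(\Phi_n-\Phi)=\Psi_n+o_p(1),\qquad\Psi_n(p)=\G_n\big(\mu-g(Q(p))\big)_+ .
\]
The process $\Psi_n$ is tight in $C[0,1]$, and it is constant wherever $g\circ Q$ is. Altogether, in supremum norm,
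\[
C_\theta=\Phi+n^{-1/2}(W_n+\Psi_n)+o_p(n^{-1/2}+\rho).
\]

The LCM operator is $1$-Lipschitz in supremum norm. It is also Hadamard directionally differentiable at the concave function $\Phi$, with derivative $\mathcal L$ \cite{BM,BF}. That is, $\sqrt n\,(\mathrm{LCM}(\Phi+n^{-1/2}w)-\Phi)\to\mathcal Lw$ in supremum norm, uniformly over $w$ in compact subsets of $C[0,1]$. Since $\mathcal L(W_n+\Psi_n)=\mathcal LW_n+\Psi_n$, we obtain
\[
\sqrt nD_\theta=\mathcal LW_n-W_n+o_p(1+\sqrt n\rho).
\]

It remains to replace $H_{n,\theta}$ in \eqref{parts}. By the uniform law of large numbers and the definition of $H_\theta$, uniformly in $p$,
\[
\int_0^pH_{n,\theta}=PX\one\{R\le Q(p)\}+o_p(1)=\int_0^p\bar H+o_p(1).
\]
Two integrations by parts give $\int D\,dH_{n,\theta}\to\int D\,d\bar H$ for smooth $D$ with compact support in $(0,1)$. By (A4), this convergence is uniform over compact sets of continuous functions that vanish at $0$ and $1$. The functions $\mathcal LW_n-W_n$ are of this kind and are tight. So the third term in \eqref{split} is
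\[
n^{-1/2}\big(\Xi_n+o_p(1+\sqrt n\rho)\big),\qquad\Xi_n=\int_0^1(\mathcal LW_n-W_n)\,d\bar H .
\]

Collecting the three terms gives
\[
\sqrt n\,\MM_n(\theta)=Z_n+\Xi_n-\sqrt nJ(\theta-\theta_0)+o_p\big(1+\sqrt n|\theta-\theta_0|\big).
\]
By consistency, we may choose $\rho_n$ so that all zero crossings lie within $\rho_n/2$ of $\theta_0$ with probability tending to one. Each coordinate of $\MM_n$ takes nonnegative and nonpositive values arbitrarily close to $\hat\theta$. Therefore
\[
\sqrt nJ(\hat\theta-\theta_0)=Z_n+\Xi_n+o_p\big(1+\sqrt n|\hat\theta-\theta_0|\big).
\]
Since $J$ is invertible and $(Z_n,\Xi_n)\xrightarrow{D}(Z,\Xi)$, the theorem follows. \qed

\end{document}
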